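\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\ol}{\overline}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks

\begin{document}
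\title[Acoustic streaming for the Boltzmann equation]
{Acoustic streaming at arbitrary Reynolds number for the Boltzmann equation in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sound that is absorbed in the bulk of a fluid drives a steady flow. The equations of this flow were obtained formally by Eckart in 1948 and, in the nonlinear regime, by Lighthill in 1978. To our knowledge they have not been derived rigorously from any compressible model. We derive them from the hard-sphere Boltzmann equation in $\R^3$. For a time-periodic potential force with an arbitrary acoustic Reynolds number, we construct non-negative time-periodic solutions for all small Knudsen numbers. On the scale of the absorption length, their time averages converge along subsequences to Leray solutions of the steady incompressible Navier--Stokes--Fourier system, with an explicit acoustic force and heat source. Below a fixed Reynolds number the limit is unique and the convergence is strong.
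\end{abstract}

\maketitle

\section{Introduction}

A hard-sphere gas that is set into vibration by a time-periodic potential force obeys the dimensionless Boltzmann equation
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF+\e E\cdot\nabla_vF=\frac1\e Q(F,F),\qquad E=\nabla_x\phi .
\end{equation}
Here $F(t,x,v)\ge0$ is the density of molecules with position $x\in\R^3$ and velocity $v\in\R^3$, and
\[
Q(F,G)=\int_{\R^3}\!\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,\big(F(v')G(v_*')-F(v)G(v_*)\big)\dd\omega\dd v_*,
\]
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. The units of time and length are set by the period and the wavelength of the emitted sound, and $\e>0$ is the Knudsen number. All functions are periodic in time, so $t\in\T=\R/2\pi\mathbb Z$. We write $\Omega=\T\times\R^3_x$, denote by $\bar g$ the time average of $g$, and put $\tilde g=g-\bar g$. The potential is real and satisfies
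\begin{equation}\label{phi}
\phi=\sum_{n\ne0}\phi_n(x)e^{-int}\in C^\infty(\T;\mathcal S(\R^3)).
\end{equation}

The force $E$ is a gradient and has zero time average, so it would leave an incompressible fluid at rest. A gas behaves differently. The source emits sound, the sound is absorbed, and the momentum that it carried drives a steady wind. This effect is called Eckart streaming, or the quartz wind. Eckart \cite{Eckart} computed it by an expansion to second order in the amplitude; see also Nyborg \cite{Nyborg}. Lighthill \cite{Lighthill} pointed out that this expansion applies only to very weak sources. He proposed instead that the mean flow solves the full steady incompressible Navier--Stokes equations, with a body force equal to the absorbed acoustic power per unit volume divided by the speed of sound. The aim of this paper is to prove this law for \eqref{B}, with no restriction on the size of $\phi$.

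The scaling in \eqref{B} is that of Lighthill's regime. Near the source the gas oscillates with speed $O(\e)$. The sound is absorbed over distances $O(\e^{-1})$, and the wind has speed $O(\e^2)$. Since the viscosity is $O(\e)$, the Reynolds numbers of the oscillation and of the wind are independent of $\e$. Both are governed by the size of $\phi$.

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=M+\e\sqrt Mf$. Then \eqref{B} becomes
\begin{equation}\label{N}
\CN(f):=\p_tf+v\cdot\nabla_xf+\frac1\e Lf+\e Df-\Gamma(f,f)-E\cdot v\sqrt M=0,
\end{equation}
where
\[
\Gamma(f,g)=\frac{Q(\sqrt Mf,\sqrt Mg)+Q(\sqrt Mg,\sqrt Mf)}{2\sqrt M},\quad Lf=-2\Gamma(\sqrt M,f),\quad D=E\cdot\Big(\nabla_v-\frac v2\Big).
\]
We denote by $\bP$ the orthogonal projection of $L^2_v$ onto $\ker L$, and write
\begin{equation}\label{macro}
\bP f=\Big(\rho+u\cdot v+\theta\frac{|v|^2-3}2\Big)\sqrt M,\qquad f^\perp=f-\bP f .
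\end{equation}

The physical theory of streaming begins with Rayleigh \cite{Rayleigh}, who studied the different mechanism that acts in boundary layers. We refer to Riley \cite{Riley} for a survey, and to Orosco--Friend \cite{OF} and Dubrovski--Friend--Manor \cite{DFM} for recent theories of streaming at large Reynolds number. These derivations rest on formal expansions.

The incompressible limit of the Boltzmann equation was formulated by Bardos, Golse and Levermore \cite{BGL}. It was justified for small smooth solutions by Bardos--Ukai \cite{BU} and Guo \cite{Guo06}, and for renormalized solutions by Golse--Saint-Raymond \cite{GSR}. For steady problems with small data, see Esposito--Guo--Kim--Marra \cite{EGKM} and Esposito--Guo--Marra \cite{EGM}. In these limits sound does not force the incompressible flow. As Lions and Masmoudi \cite{LM} observed for the low Mach number limit, the averaged self-interaction of acoustic waves is a gradient to leading order. Streaming comes from the next order.

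Time-periodic solutions of the Boltzmann equation in the whole space were constructed by Ukai \cite{Ukai} for a source term, and by Duan--Ukai--Yang--Zhao \cite{DUYZ} for a force in dimension at least five. Duan and Ni \cite{DN} proved existence and stability in $\R^3$ for forces that are small in $\dot B^{-3/2}_{2,\infty}\cap\dot H^4$. Small data results for soft potentials and for the Vlasov--Poisson--Boltzmann system are in \cite{LLZZ,DNY}. For compressible viscous fluids with a small periodic force, see Kagei--Tsuda \cite{KT}, Tsuda \cite{Tsuda} and Deguchi \cite{Deg1}. Deguchi \cite{Deg2} also proved the low Mach number limit for a small stationary force. The streaming regime lies outside this theory. Indeed, if \eqref{B} is rescaled to Knudsen number one, the force becomes $\e^2E(\e t,\e x)$, whose $\dot B^{-3/2}_{2,\infty}$-norm is of order $\e^{-1}$.

To state our results, we describe the sound field. Let $\mu,\kappa>0$ be the viscosity and the thermal diffusivity, defined in \eqref{coef} below. The speed of sound, the diffusivity of sound, the absorption coefficients and the wave numbers are
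\[
c=\sqrt{\frac53},\qquad \delta=\frac43\mu+\frac23\kappa,\qquad \gamma_n=\frac{\delta n^2}{c^3},\qquad k_n=\frac nc+\frac{i\e\gamma_n}2 .
\]
Let $w=\sum_{n\neq0}w_ne^{-int}$, where $w_n\in L^2$ solves $-(\Delta+k_n^2)w_n=\phi_n$. That is,
\begin{equation}\label{w}
w_n=\Phi_n*\phi_n,\qquad \Phi_n(x)=\frac{e^{ik_n|x|}}{4\pi|x|}.
\end{equation}
The sound field $a=a_\e$ is the macroscopic function \eqref{macro} with the coefficients
\begin{equation}\label{a}
\rho_a=-c^{-2}\Delta w,\qquad u_a=c^{-2}\nabla\p_tw,\qquad \theta_a=\tfrac23(\rho_a+\e\kappa\p_t\rho_a).
\end{equation}
Our first result gives exact periodic solutions whose oscillating part is close to $a_\e$.

\begin{thm}\label{T1}
Let $\phi$ satisfy \eqref{phi}. There are constants $\e_0,C>0$, depending on $\phi$, such that for $0<\e\le\e_0$ equation \eqref{B} has a time-periodic solution $F_\e=M+\e\sqrt Mf_\e\ge0$ of class $C^1$ with
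\begin{gather}
\|f_\e\|_{L^\infty_{t,x,v}}+\|f_\e\|_{L^6(\Omega;L^2_v)}\le C,\qquad \|\nabla_x\bar f_\e\|_{L^2_{x,v}}\le C\e^{1/2},\label{T1a}\\
\|\tilde f_\e-a_\e\|_{L^2_{t,x,v}}\le C,\qquad \|\tilde f_\e-a_\e\|_{L^\infty_{t,x,v}}\le C\e^{3/40}.\label{T1b}
\end{gather}
\end{thm}

For comparison, when the source radiates, $a_\e$ is of order $\e^{-1/2}$ in $L^2$ and of order one in $L^\infty$.

Next we identify the mean flow. With $\hat\psi(\xi)=\int e^{-ix\cdot\xi}\psi\dd x$, the power radiated by the $n$-th harmonic per unit solid angle is
\[
I_n(\omega)=\frac{n^4}{8\pi^2c^5}\Big|\hat\phi_n\Big(\frac{n\omega}c\Big)\Big|^2,\qquad \omega\in\mathbb S^2,\quad n\ge1 .
\]
In the variable $y=\e x$, the absorbed power per unit volume and the acoustic force are
\begin{equation}\label{FW}
\CW(y)=\sum_{n\ge1}\gamma_nI_n\Big(\frac y{|y|}\Big)\frac{e^{-\gamma_n|y|}}{|y|^2},\qquad \CF(y)=\frac{\CW(y)}c\,\frac y{|y|}.
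\end{equation}
Lighthill's equations, together with the equation for the temperature, read
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&U\cdot\nabla U+\nabla\mathcal P-\mu\Delta U=\CF,\qquad \dv U=0,\\
&\tfrac52\,(U\cdot\nabla\Theta-\kappa\Delta\Theta)=\CW,
\end{aligned}\right.\qquad y\in\R^3 .
\end{equation}
Let $\dot H^1=\{g\in L^6(\R^3):\nabla g\in L^2\}$. A \emph{Leray solution} of \eqref{NSF} is a distributional solution $(U,\Theta)\in\dot H^1$ such that
\begin{equation}\label{EI}
\mu\|\nabla U\|_{L^2}^2\le\int\CF\cdot U\dd y,\qquad \frac52\kappa\|\nabla\Theta\|^2_{L^2}\le\int\CW\,\Theta\dd y .
\end{equation}

\begin{thm}\label{T2}
Let $F_\e$ be the solutions constructed in Theorem \ref{T1}, and set
\[
g_\e(y,v)=\frac{\bar F_\e(y/\e,v)-M}{\e^2\sqrt M}.
\]
\begin{itemize}
\item[(i)] Every sequence $\e\to0$ has a subsequence along which
\begin{equation}\label{conv}
g_\e\longrightarrow\Big(U\cdot v+\Theta\frac{|v|^2-5}2\Big)\sqrt M
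\end{equation}
weakly in $\dot H^1(\R^3;L^2_v)$ and strongly in $L^q_{\rm loc}(\R^3;L^2_v)$ for $q<6$, where $(U,\Theta)$ is a Leray solution of \eqref{NSF}.
\item[(ii)] The wind $U$ vanishes identically if and only if every $I_n$ is constant on $\mathbb S^2$.
\end{itemize}
\end{thm}

The passage to a subsequence is unnecessary below a fixed Reynolds number.

\begin{thm}\label{T3}
There is an absolute constant $\mathcal I_0>0$ with the following property. If $\mathcal I:=\sum_{n\ge1}\|I_n\|_{L^\infty}\le\mathcal I_0$, then \eqref{NSF} has exactly one Leray solution, and $|U(y)|\le C\mathcal I/|y|$. Moreover, \eqref{conv} holds for the whole family, strongly in $\dot H^1(\R^3;L^2_v)$.
\end{thm}

\begin{rem}
For large $\CF$, uniqueness for \eqref{NSF} is not known, which is why Theorem \ref{T2} involves subsequences. We make no claim about the uniqueness or the dynamical stability of $F_\e$.
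\end{rem}

As an example, take $\phi=\lambda e^{-|x|^2/2}\cos(x_3/c-t)$ with any $\lambda\ne0$. Only the first harmonic is present, and
\[
I_1(\omega)=\frac{\pi\lambda^2}{4c^5}e^{-\frac65(1-\omega_3)} .
\]
The net thrust $\int\CF\dd y=c^{-1}\int_{\mathbb S^2}\omega I_1\dd\omega$ points along the $x_3$-axis. It is proportional to $\lambda^2$, so it can be arbitrarily large.

Eckart considered a collimated beam, which comes from a source many wavelengths wide. Our proof covers such sources as well. Let $\psi_1,\dots,\psi_m\in\mathcal S(\R^3)$ and $\omega_1,\dots,\omega_m\in\mathbb S^2$, and define
\begin{equation}\label{beam}
\phi=-2\,{\rm Re}\sum_{n=1}^me^{-int}(\Delta+k_n^2)\big[\e\psi_n(\e x)e^{in\omega_n\cdot x/c}\big].
\end{equation}

\begin{thm}\label{T4}
For the potentials \eqref{beam}, Theorem \ref{T1} and Theorem \ref{T2}\,{\rm(i)} hold with constants independent of $\e$ and with
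\[
\CW=\sum_{n=1}^m\CW_n,\qquad \CF=\frac1c\sum_{n=1}^m\CW_n\,\omega_n,\qquad \CW_n=\frac{2\delta n^6}{c^8}|\psi_n|^2 .
\]
Every vector field $\CF\in C_c^\infty(\R^3;\R^3)$ arises in this way from six beams.
\end{thm}

We now explain the three main points of the proof.

First, the sound field is not a small perturbation in Sobolev spaces. On oscillating microscopic sources, the inverse of $\p_t+v\cdot\nabla_x+\e^{-1}L$ has norm of order one in $L^2$, and the operator $\Gamma(a,\cdot)$ is as large as $\phi$. However, the inverse is this large only on thin shells around the spheres $c|\xi|=|n|$. The contribution of these shells is small in $L^4\cap L^\infty$, and the rest is small in $L^2$. The inverse is therefore small as a map into a sum space $X_*$ on which $\Gamma$ is still bounded (Proposition \ref{Plin}).

Second, the wind has size $\e^{1/2}$ in $\dot H^1$, whereas the divergence of the Reynolds stress $\ol{\tilde u\otimes\tilde u}$ has size one in $\dot H^{-1}$. We use the balance laws of the exact solution to carry the cancellation of \cite{LM} one order further. What remains, up to gradients and small errors, is Eckart's force $-\e\delta\,\ol{\p_t\rho_a\nabla\rho_a}$. A companion identity produces the heat source (Proposition \ref{Pmean}).

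Third, the wind decays slowly and solves a large data problem, so we cannot find it by contraction. We treat the low frequencies $Z$ of $\bP\bar f$ as a parameter and solve for everything else. The remaining equation for $Z$ is a weakly continuous perturbation of the steady Navier--Stokes--Fourier system. We solve it by Leray's energy argument \cite{Leray} in its Galerkin form \cite{Galdi}.

Section 2 collects notation and facts about the collision operator. Section 3 studies the sound field. Theorem \ref{T1} is proved in Section 4, and Theorems \ref{T2}--\ref{T4} in Section 5.

\section{Preliminaries}

\subsection{Notations}
From now on $\e$ is small and $\ell=|\log\e|$. The constants in $\lesssim$ may depend on $\phi$ but not on $\e$. We write $g=O_{\mathcal X}(\lambda)$ if $\|g\|_{\mathcal X}\lesssim\lambda$. The inner product and the norm of $L^2_v$ are $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$, and $\|\cdot\|$ is the $L^2$-norm in all the variables of a function. We put $\langle z\rangle=(1+|z|^2)^{1/2}$ and $|g|_\nu=|\nu^{1/2}g|_2$, where $\nu$ is the collision frequency. The symbol $\p^\alpha$ denotes derivatives in $(t,x)$, and $\nabla=\nabla_x$. The dual of $\dot H^1$ is $\dot H^{-1}$; it contains $L^{6/5}$.

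For a function on $\Omega$, $\hat g(n,\xi)$ is its Fourier coefficient at $e^{i(x\cdot\xi-nt)}$. We fix
\[
\Lambda=\e^{-3/40},\qquad\text{so that}\quad \Lambda^{-5}=\e^{3/8},\quad \e^{1/4}\Lambda^2\le1 .
\]
Define $g_L$ by $\hat g_L=\mathbf 1_{|\xi|\le\Lambda}\hat g$, and let $g_H=g-g_L$. The operator
\[
\Pi g=\bP\bar g_L
\]
is an orthogonal projection in $L^2(\Omega\times\R^3_v)$. We use the norms
\[
\|g\|_{X_q}=\sum_{|\alpha|+|\beta|\le5}\big\||\p^\alpha\p_v^\beta g|_\nu\big\|_{L^q(\Omega)},\qquad
\|g\|_{Y}=\sum_{|\alpha|+|\beta|\le5}\|\nu^{-1/2}\p^\alpha\p_v^\beta g\|,
\]
and the spaces $X=X_2$ and $X_*=X+(X_4\cap X_\infty)$. By Sobolev's inequality, $X$ embeds in $C^1_b(\Omega\times\R^3_v)$, and $X_*$ embeds in $L^\infty(\Omega\times\R^3_v)$.

\subsection{Estimates of the collision operator}
The next proposition is classical. See \cite{CIP,Glassey} for (i), \cite{Guo02,Guo06} for (ii), and \cite{BGL} for (iii).

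\begin{prop}\label{Pcol}
{\rm(i)} The operator $L$ is self-adjoint and $\langle Lg,g\rangle\gtrsim|g^\perp|^2_\nu$. One has $L=\nu-K$, where $\nu\sim\langle v\rangle$ is smooth and its derivatives of positive order are bounded. Moreover $K=K_2-K_1$, where $K_ig(v)=\int \mathsf k_i(v,z)g(v+z)\dd z$ and
\[
\mathsf k_1=C_1|z|e^{-\frac{|z|^2+|2v+z|^2}8},\qquad \mathsf k_2=\frac{C_2}{|z|}e^{-\frac{|z|^2+\zeta^2}8},\qquad \zeta=\frac{(2v+z)\cdot z}{|z|}.
\]
If $\Gamma^+$ denotes the gain part of $\Gamma$, then $K_2=2\Gamma^+(\sqrt M,\cdot)$.

{\rm(ii)} One has $\bP\Gamma(f,g)=0$, and both $\Gamma$ and $\Gamma^+$ satisfy
\begin{equation}\label{Gam}
|\nu^{-1/2}\p_v^\beta\Gamma(f,g)|_2\lesssim\sum_{\beta_1+\beta_2\le\beta}|\p_v^{\beta_1}f|_\nu|\p_v^{\beta_2}g|_\nu .
\end{equation}

{\rm(iii)} Let $A=(v\otimes v-\frac{|v|^2}3{\rm Id})\sqrt M$ and $B=\frac{|v|^2-5}2v\sqrt M$. Let $A^\sharp,B^\sharp\perp\ker L$ solve $LA^\sharp=A$ and $LB^\sharp=B$. There are $\mu,\kappa>0$ such that, in the notation \eqref{macro},
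\begin{equation}\label{coef}
\langle A^\sharp,A:\nabla u\rangle=\mu\sigma(u),\qquad \langle B^\sharp,B\cdot\nabla\theta\rangle=\tfrac52\kappa\nabla\theta,\qquad \langle A^\sharp,B\rangle=\langle B^\sharp,A\rangle=0,
\end{equation}
where $\sigma(u)=\nabla u+\nabla u^T-\frac23(\dv u){\rm Id}$. Furthermore,
\begin{gather}
(v\cdot\nabla\bP f)^\perp=A:\nabla u+B\cdot\nabla\theta,\qquad \Gamma(\bP f,\bP f)=\tfrac12L\big((\bP f)^2/\sqrt M\big),\label{id1}\\
\langle A^\sharp,\Gamma(\bP f,\bP f)\rangle=u\otimes u-\tfrac13|u|^2{\rm Id},\qquad \langle B^\sharp,\Gamma(\bP f,\bP f)\rangle=\tfrac52\theta u.\label{id2}
\end{gather}
\end{prop}

From \eqref{Gam} and Leibniz's rule we obtain
\begin{equation}\label{prod}
\|\Gamma(f,g)\|_Y\lesssim\|f\|_{X_{q_1}}\|g\|_{X_{q_2}}\ \ \text{if }\ \tfrac1{q_1}+\tfrac1{q_2}=\tfrac12,\qquad \|\Gamma(f,g)\|_Y\lesssim\|f\|_{X_*}\|g\|_{X_*}.
\end{equation}
The first bound is H\"older's inequality. For the second it remains to treat $f,g\in X$. If one factor carries no derivative, we use $H^3(\Omega)\subset L^\infty$. Otherwise both carry at most four, and we use $H^1(\Omega)\subset L^4$.

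We also need the known smoothing property of $K$, and we include the short proof.

\begin{lem}\label{LK}
For all integers $j,l\ge0$ and $i=1,2$,
\[
\|\langle v\rangle^lK_ig\|_{H^{j+1}_v}+\|\langle v\rangle^{l+1}K_ig\|_{H^j_v}\lesssim\|\langle v\rangle^lg\|_{H^j_v}.
\]
In particular, $K$ is compact on $H^j_v$, and $A^\sharp,B^\sharp$ are Schwartz functions.
\end{lem}

\begin{proof}
Let $\mathsf k=|z|^{-2}e^{-(|z|^2+\zeta^2)/16}$. Since $|\nabla_v\zeta|=2$ and $|\nabla_z\zeta|\le1+2|v|/|z|$, we have $|\p_v^\beta\mathsf k_i|\lesssim\mathsf k$ and $|\nabla_z\p_v^\beta\mathsf k_i|\lesssim\langle v\rangle\mathsf k$. Integrating first over the direction of $z$ gives $\int\langle z\rangle^l\mathsf k\dd z\lesssim\langle v\rangle^{-1}$. Also $\mathsf k(v+z,-z)=\mathsf k(v,z)$. By Schur's test, the kernel $\langle v\rangle\langle z\rangle^l\mathsf k$ defines a bounded operator on $L^2_v$ for every $l$. Now use $\langle v\rangle\lesssim\langle z\rangle\langle v+z\rangle$ in
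\[
\p_v^\beta K_ig=\sum_{\beta'\le\beta}\binom\beta{\beta'}\int\p_v^{\beta-\beta'}\mathsf k_i(v,z)\,(\p^{\beta'}g)(v+z)\dd z,
\]
after one integration by parts in $z$ if $|\beta'|=j+1$. This proves the estimate. Compactness follows from Rellich's theorem. The last claim follows by iterating $A^\sharp=\nu^{-1}(A+KA^\sharp)$ and the same identity for $B^\sharp$.
\end{proof}

\subsection{Balance laws}
To a function $f$ we associate, besides $(\rho,u,\theta)$, the quantities
\[
p=\rho+\theta,\qquad s=\tfrac35\theta-\tfrac25\rho,\qquad \Sigma=\langle f^\perp,A\rangle,\qquad J=\langle f^\perp,B\rangle .
\]
Note that $p=c^2(\rho+s)$ and $\frac52\theta=p+\frac52s$. For a polynomial $\psi(v)$,
\[
\langle Df,\psi\sqrt M\rangle=-\langle f,E\cdot\nabla_v\psi\,\sqrt M\rangle .
\]
Hence $\bP Df^\perp=0$, and the moments of $\CN(f)$ are
\begin{align}
\langle\CN(f),\sqrt M\rangle&=\p_t\rho+\dv u,\label{b1}\\
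\CM:=\langle\CN(f),v\sqrt M\rangle&=\p_tu+\nabla p+\dv\Sigma-E-\e\rho E,\label{b2}\\
\CQ:=\langle\CN(f),\tfrac{|v|^2-5}2\sqrt M\rangle&=\tfrac52\p_ts+\dv J-\e u\cdot E.\label{b3}
\end{align}

\section{The sound field}

\subsection{The approximate solution}

\begin{lem}\label{Lw}
For every spatial multi-index $\alpha$ and every $j\ge0$,
\begin{equation}\label{env}
|\p_x^\alpha w_n(x)|\le C_{\alpha,j}|n|^{-j}\langle x\rangle^{-1}\langle\e x\rangle^{-2},\qquad \|\phi\|_{H^j(\Omega)}\le C_j .
\end{equation}
\end{lem}

\begin{proof}
Since $\gamma_n\ge\gamma_1$, we have $|\Phi_n(x-z)|\lesssim|x-z|^{-1}\langle\e x\rangle^{-2}\langle z\rangle^2$. By \eqref{phi}, $|\p^\alpha_x\phi_n(z)|\lesssim|n|^{-j}\langle z\rangle^{-6}$. It remains to use $\int|x-z|^{-1}\langle z\rangle^{-4}\dd z\lesssim\langle x\rangle^{-1}$.
\end{proof}

Apart from Lemma \ref{Lforce}, the proofs of Theorems \ref{T1} and \ref{T2}\,(i) use only \eqref{env} and the fact that $\phi$ is real with $\bar\phi=0$. Integrating \eqref{env}, we find for every $\alpha$
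\begin{equation}\label{wq}
\e^{1/2}\|\p^\alpha w\|_{L^2}+\e^{1/4}\|\p^\alpha w\|_{L^{12/5}}+\ell^{-1}\|\p^\alpha w\|_{L^3}+\|\p^\alpha w\|_{L^4\cap L^\infty}\lesssim1 .
\end{equation}
We add the Chapman--Enskog correction to the sound field and set
\[
f_a=a-\e\,(A^\sharp:\nabla u_a+B^\sharp\cdot\nabla\theta_a).
\]
Then $\bar f_a=0$, $\|f_a\|_{X_3}\lesssim\ell$ and $\|f_a\|_{X_4\cap X_\infty}\lesssim1$. Since $u_a$ is a gradient, \eqref{a} and \eqref{coef} give
\begin{equation}\label{aid}
\dv u_a=-\p_t\rho_a,\quad c^2s_a=\tfrac23\e\kappa\p_t\rho_a,\quad \dv\Sigma_a=\tfrac43\e\mu\nabla\p_t\rho_a,\quad J_a=-\tfrac52\e\kappa\nabla\theta_a .
\end{equation}

\begin{lem}\label{Lres}
The residual $\mathcal R_a=(\p_t+v\cdot\nabla+\e^{-1}L)f_a-E\cdot v\sqrt M$ has zero time average, and
\[
\|\mathcal R_a^\perp\|_Y\lesssim\e^{1/2},\qquad \|\bP\mathcal R_a\|_Y\lesssim\e .
\]
\end{lem}

\begin{proof}
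By \eqref{id1}, $\mathcal R_a^\perp=((\p_t+v\cdot\nabla)f_a^\perp)^\perp$, and \eqref{wq} gives the first bound. Let $\Box=c^{-2}\p_t^2-\Delta$. Expanding $k_n^2$, we get
\begin{equation}\label{wave}
\Box w=\phi+\e\delta c^{-4}\p_t^3w-\tfrac14\e^2\delta^2c^{-6}\p_t^4w .
\end{equation}
In particular $\Box w=O_{H^j}(1)$ for every $j$. The moment of $\mathcal R_a$ against $\sqrt M$ vanishes by \eqref{aid}. By \eqref{aid} and \eqref{wave}, the other two moments are
\begin{align*}
\p_tu_a+\nabla p_a+\dv\Sigma_a-E&=\nabla\big(\Box w-\phi+\e\delta\p_t\rho_a\big)=\nabla\big(\e\delta c^{-2}\p_t\Box w-\tfrac14\e^2\delta^2c^{-6}\p_t^4w\big),\\
\tfrac52\p_ts_a+\dv J_a&=\tfrac53\e\kappa\big(\Box\rho_a-\e\kappa\Delta\p_t\rho_a\big).
\end{align*}
Both are $O_{H^j}(\e)$ for every $j$.
\end{proof}

\subsection{The acoustic force}
Define
\begin{equation}\label{sFW}
\sF=-\e\delta\,\ol{\p_t\rho_a\nabla\rho_a},\qquad \sW=\e\delta\,\ol{(\p_t\rho_a)^2},\qquad (\CF_\e,\CW_\e)(y)=\e^{-3}(\sF,\sW)(y/\e).
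\end{equation}
By \eqref{wq} and \eqref{env},
\begin{equation}\label{FWb}
\|(\sF,\sW)\|_{L^{6/5}}\lesssim\e^{1/2},\qquad \|(\sF,\sW)\|\lesssim\e,\qquad |(\CF_\e,\CW_\e)(y)|\lesssim|y|^{-2}\langle y\rangle^{-4}.
\end{equation}

\begin{lem}\label{Lforce}
If $\phi$ satisfies \eqref{phi}, then $(\CF_\e,\CW_\e)$ converges in $L^{6/5}(\R^3)$ to the pair \eqref{FW}.
\end{lem}

\begin{proof}
The majorant in \eqref{FWb} lies in $L^{6/5}$, so pointwise convergence suffices. Let $\rho_n=-c^{-2}\Delta w_n$, with complex conjugate $\rho_n^*$. By Parseval's identity,
\begin{equation}\label{pars}
\sW=2\e\delta\sum_{n\ge1}n^2|\rho_n|^2,\qquad \sF=2\e\delta\sum_{n\ge1}n\,{\rm Im}(\rho_n^*\nabla\rho_n).
\end{equation}
Fix $y\ne0$, and let $\omega=y/|y|$ and $x=y/\e$. For $\psi\in\mathcal S$,
\[
4\pi|x|e^{-ik_n|x|}(\Phi_n*\psi)(x)=\int\frac{|x|}{|x-z|}e^{ik_n(|x-z|-|x|)}\psi(z)\dd z\longrightarrow\hat\psi\Big(\frac{n\omega}c\Big).
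\]
Indeed, the exponential in the integral is bounded by $e^{\gamma_n|y|/2}$. Dominated convergence applies on $|z|\le|x|/2$, and the rest tends to zero by the decay of $\psi$. Taking $\psi=\Delta\phi_n$ and $\psi=\nabla\Delta\phi_n$, we get
\[
\e^{-1}e^{-ik_n|x|}(\rho_n,\nabla\rho_n)(x)\longrightarrow\frac{n^2\hat\phi_n(n\omega/c)}{4\pi c^4|y|}\Big(1,\frac{in\omega}c\Big).
\]
We insert this in \eqref{pars}, where \eqref{env} allows us to pass to the limit term by term. Since $|e^{ik_n|x|}|^2=e^{-\gamma_n|y|}$, the limit is \eqref{FW}.
\end{proof}

\section{Existence of time-periodic solutions}

\subsection{Linear estimates away from the mean flow}
For $G\in Y$ with $\Pi G=0$, we put
\[
\|G\|_\e=\|G^\perp\|_Y+\e^{-1}\|\bP G\|_Y
\]
and consider the problem
\begin{equation}\label{lin}
(I-\Pi)(\p_t+v\cdot\nabla)r+\e^{-1}Lr+\e Dr^\perp=G,\qquad \Pi r=0 .
\end{equation}
The velocity derivative in $D$ is handled by Guo's energy method with mixed derivatives \cite{Guo02}, which was used for external forces in \cite{DUYZ,DN}.

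\begin{prop}\label{Plin}
Problem \eqref{lin} has a unique solution $r=\mathcal TG\in X$, and
\begin{equation}\label{linest}
\|r\|_X+\e^{-1}\|r^\perp\|_X+\Lambda\|r_H\|_X+\Lambda\|\bP r_L\|_{X_4\cap X_\infty}\lesssim\|G\|_\e .
\end{equation}
In particular, $\|\mathcal TG\|_{X_*}\lesssim\Lambda^{-1}\|G\|_\e$.
\end{prop}

\begin{proof}
For $0<\eta\le1$, let $D_\eta$ be obtained from $D$ by replacing $\nabla_v$ with centered difference quotients of step $\eta$. For fixed $\eta$ it is bounded from $X$ to $Y$. These quotients are skew-adjoint, commute with derivatives, and are bounded by $\nabla_v$ in $L^2$. Since also $|v|\lesssim\nu$, we have, uniformly in $\eta$,
\begin{equation}\label{Deta}
\Big|\int_\Omega\langle\p^\alpha\p_v^\beta D_\eta g,\p^\alpha\p_v^\beta g\rangle\Big|\lesssim\|g\|_X^2,\qquad \|\langle D_\eta g,\psi\rangle\|_{H^5(\Omega)}\lesssim\|g\|_{H^5(\Omega;L^2_v)},
\end{equation}
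for $|\alpha|+|\beta|\le5$ and each fixed $\psi\in\mathcal S(\R^3_v)$. Let $0\le\tau\le1$, and let $r\in X$ solve
\begin{equation}\label{reg}
(I-\Pi)(\p_t+v\cdot\nabla)r+\e^{-1}Lr+\tau\e(D_\eta r^\perp)^\perp=G,\qquad \Pi r=0 .
\end{equation}
In Steps 1--3 we prove \eqref{linest} for $r$, uniformly in $\tau$ and $\eta$. We may assume $\|G\|_\e\le1$. Set
\[
e_j=\sum_{|\beta|=j,\ |\alpha|\le5-j}\|\nu^{1/2}\p^\alpha\p_v^\beta r^\perp\|,\qquad 0\le j\le5 .
\]

\emph{Step 1. The macroscopic part.} Define
\[
b(n,\xi)=\e^{-1}|\hat r^\perp|_2+\e^{-1}|\bP\hat G|_2+|\nu^{-1/2}\hat G^\perp|_2+\big|\big\langle\widehat{D_\eta r^\perp},(A^\sharp,B^\sharp)\big\rangle\big| .
\]
By \eqref{Deta},
\begin{equation}\label{bnorm}
\|(1+|n|+|\xi|)^5b\|_{L^2(\mathbb Z\times\R^3)}\lesssim1+\e^{-1}e_0 .
\end{equation}
If $n=0$ and $|\xi|\le\Lambda$, then $\bP\hat r=0$. Consider any other frequency; there $\Pi$ drops out of \eqref{reg}. The symmetric operator $\bP(v\cdot\xi)$ on $\ker L$ has the eigenvalues $0$ and $\pm c|\xi|$. Applying $\bP$ to \eqref{reg} thus gives
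\begin{equation}\label{m1}
d\,|\bP\hat r|_2\lesssim\e\langle\xi\rangle b,\qquad d=\min\big\{|n|,\,\big||n|-c|\xi|\big|\big\}.
\end{equation}
We claim that also
\begin{equation}\label{m2}
|\bP\hat r|_2\lesssim(\langle\xi\rangle^{-1}+\e)\,b .
\end{equation}
If $|n|\ge2c|\xi|$, then $d\ge|n|/2\gtrsim\langle\xi\rangle$, and \eqref{m2} follows from \eqref{m1}. If $|n|<2c|\xi|$, then $|\xi|\gtrsim1$. We pair \eqref{reg} with $A^\sharp$ and $B^\sharp$ and use \eqref{coef} and \eqref{id1}. As $|\widehat{\sigma(u)}|\gtrsim|\xi||\hat u|$, the fields of $r$ satisfy
\[
|\xi|(|\hat u|+|\hat\theta|)\lesssim(|n|+|\xi|)|\hat r^\perp|_2+b\lesssim(1+\e|\xi|)b .
\]
Pairing with $v\sqrt M$ gives $|\xi||\hat p|\lesssim|n||\hat u|+\e|\xi|b$. This proves \eqref{m2}. Consequently,
\begin{equation}\label{m3}
\|\bP r\|_X\lesssim1+\e^{-1}e_0 .
\end{equation}

\emph{Step 2. The microscopic part.} We carry out the energy estimates for each $(n,\xi)$ and then sum. This is legitimate at top order, because multiplication by $-in+iv\cdot\xi$ maps $\nu^{-1/2}L^2_v$ into $\nu^{1/2}L_v^2$ and is skew-symmetric. Apply $\p^\alpha$, $|\alpha|\le5$, to \eqref{reg} and pair with $\p^\alpha r$. Coercivity and \eqref{Deta} yield
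\begin{equation}\label{e0}
\e^{-1}e_0^2\lesssim e_0+\e\|\bP r\|_X+\e\|r^\perp\|_X^2 .
\end{equation}
The microscopic part of \eqref{reg} is
\[
(\p_t+v\cdot\nabla+\e^{-1}\nu+\tau\e D_\eta)r^\perp=G^\perp+\e^{-1}Kr^\perp+\bP(v\cdot\nabla+\tau\e D_\eta)r^\perp-(v\cdot\nabla\bP r)^\perp .
\]
Apply $\p^\alpha\p_v^\beta$ with $|\beta|=j\ge1$ and $|\alpha|\le5-j$, and pair with $\p^\alpha\p_v^\beta r^\perp$. The commutators with $v\cdot\nabla$ and $\nu$ contain at most $j-1$ velocity derivatives. By Lemma \ref{LK}, the term with $K$ is also controlled by $j-1$ velocity derivatives. Hence
\begin{equation}\label{ej}
\e^{-1}e_j^2\lesssim e_j\Big(1+\|\bP r\|_X+\e^{-1}\sum_{i<j}e_i\Big)+\e\|r^\perp\|_X^2 .
\end{equation}
From \eqref{m3}--\eqref{ej} we get, by induction, $e_j\lesssim\e(1+\|r^\perp\|_X)$ for $0\le j\le5$. Summing and absorbing, we obtain $\|r^\perp\|_X\lesssim\e$. Thus \eqref{bnorm} and \eqref{m3} are $O(1)$.

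\emph{Step 3. The gain of $\Lambda^{-1}$.} By \eqref{m2}, $\|r_H\|_X\lesssim\Lambda^{-1}$. By \eqref{m1} and \eqref{m2},
\[
|\bP\hat r_L|_2\lesssim\mathfrak m\,b,\qquad \mathfrak m=\mathbf 1_{n\ne0,\ |\xi|\le\Lambda}\min\{1,\e\Lambda/d\}.
\]
For $|n|\ge2c\Lambda$ we have $\int\mathfrak m^2\dd\xi\lesssim\e^2\Lambda^5n^{-2}$. For the other $n\neq0$, polar coordinates give $\int\mathfrak m^2\dd\xi\lesssim\e^2\Lambda^5n^{-2}+\e\Lambda^3$. Hence $\|\mathfrak m\|_{L^2}^2\lesssim\e\Lambda^4$. The Cauchy--Schwarz inequality and \eqref{bnorm} yield $\|\bP r_L\|_{X_\infty}\lesssim\e^{1/2}\Lambda^2$. Interpolation with $\|\bP r_L\|_X\lesssim1$ gives $\|\bP r_L\|_{X_4}\lesssim\e^{1/4}\Lambda\le\Lambda^{-1}$. This proves \eqref{linest} for \eqref{reg}.

\emph{Step 4. Existence.} Let first $\tau=0$, and fix $(n,\xi)$. Multiplication by $-in+iv\cdot\xi+\e^{-1}\nu$ is an isomorphism from $\nu^{-1/2}H^5_v$ onto $\nu^{1/2}H^5_v$. By Lemma \ref{LK}, the operator $-in+iv\cdot\xi+\e^{-1}L$ is Fredholm of index zero between these spaces. If $g$ lies in its kernel, coercivity gives $g^\perp=0$, and then $(v\cdot\xi-n)g=0$. So the operator is invertible for $(n,\xi)\ne0$. For $n=0$ and $|\xi|\le\Lambda$ we use instead
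\[
g\mapsto(iv\cdot\xi\,g^\perp)^\perp+\e^{-1}Lg+\bP g .
\]
This is a finite rank perturbation of the previous operator. It is coercive, hence invertible, and its inverse preserves microscopic functions. In both cases the inverse is continuous in $\xi$. Therefore \eqref{reg} has a solution in $X$ when $\hat G$ has compact support in $(n,\xi)$. By \eqref{linest} and density, it has one for every $G$.

For fixed $\eta$, the method of continuity in $\tau$ now gives a solution for $\tau=1$. As $\eta\to0$, a subsequence converges weakly in $X$. Since $\bP Dr^\perp=0$, the limit solves \eqref{lin}, and it satisfies \eqref{linest}.

\emph{Step 5. Uniqueness.} Let $r\in X$ solve \eqref{lin} with $G=0$. Pairing with $r$ gives $\e^{-1}\|\nu^{1/2}r^\perp\|^2\lesssim\e\|\nu^{1/2}r^\perp\|^2$, so $r^\perp=0$. Then $(v\cdot\xi-n)\hat r=0$ outside the set $\{n=0,\ |\xi|\le\Lambda\}$. On that set $\hat r=0$ because $\Pi r=0$. Hence $r=0$.
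\end{proof}

\subsection{The nonlinear problem for a given mean flow}
Let $\CH$ be the Hilbert space of real functions
\[
Z=\Big(\pi+\su\cdot v+\vartheta\frac{|v|^2-5}2\Big)\sqrt M,\qquad \|Z\|_\CH^2=\|\nabla\pi\|^2+\mu\|\nabla\su\|^2+\tfrac52\kappa\|\nabla\vartheta\|^2,
\]
where the fields $\pi,\su,\vartheta\in\dot H^1$ have spectrum in $\{|\xi|\le\Lambda\}$ and $\dv\su=0$. For $Z$ one has $p=\pi$ and $\theta=\vartheta$. By \eqref{FWb} there is $R>1$, independent of $\e$, such that
\begin{equation}\label{R}
\Big|\int(\sF\cdot\su+\sW\vartheta)\dd x\Big|\le(R-1)\e^{1/2}\|Z\|_\CH\qquad\text{for all }Z\in\CH .
\end{equation}
We fix this $R$ and let $\mathcal B=\{Z\in\CH:\|Z\|_\CH\le R\e^{1/2}\}$. All estimates below are uniform in $Z\in\mathcal B$.

The function $\Gamma(Z,Z)$ need not be square integrable. We remove it by the corrector $Z_2=\frac12(Z^2/\sqrt M)^\perp$, which satisfies $LZ_2=\Gamma(Z,Z)$. Since $\Lambda^5\e^{1/2}=\e^{1/8}$, the inequalities of Bernstein and Sobolev give
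\begin{equation}\label{Zb}
\|\nabla Z\|_X+\|Z\|_{X_6}\lesssim\e^{1/8},\quad \|Z\|_{X_\infty}\lesssim\Lambda^{1/2}\e^{1/8}\le\e^{1/16},\quad \|Z_2\|_{X_3\cap X_\infty}+\|\nabla Z_2\|_X\lesssim1 .
\end{equation}
The functions $f_a$, $Z$ and $Z_2$ are finite sums of fields on $\Omega$ multiplied by fixed Schwartz functions of $v$. Their bounds are therefore unaffected by further weights or derivatives in $v$.

\begin{prop}\label{Paux}
For each $Z\in\mathcal B$ one can choose $r=\mathcal TG$, with $\|G\|_\e\lesssim1$, such that
\begin{equation}\label{ans}
f=f[Z]:=f_a+Z+\e Z_2+r\qquad\text{satisfies}\qquad (I-\Pi)\CN(f)=0,
\end{equation}
and such that $Z\mapsto\CN(f[Z])$ is weakly sequentially continuous from $\mathcal B$ to $L^2$.
\end{prop}

\begin{proof}
For $f$ of the form \eqref{ans}, we have
\[
\CN(f)=(\p_t+v\cdot\nabla+\e^{-1}L)r+\e Dr^\perp-\CG_Z(r),
\]
where
\[
\CG_Z(r)=\Gamma(f-Z,f-Z)+2\Gamma(Z,f-Z)-\mathcal R_a-v\cdot\nabla(Z+\e Z_2)-\e D(f-r^\perp).
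\]
So we need a fixed point of $\Psi(G)=(I-\Pi)\CG_Z(\mathcal TG)$.

We first bound $\Psi(0)$. The two collision terms are microscopic. By \eqref{prod} and \eqref{Zb}, their $Y$-norms are at most a constant times
\[
\|f_a+\e Z_2\|_{X_4}^2+\|Z\|_{X_6}\|f_a+\e Z_2\|_{X_3}\lesssim1+\e^{1/8}\ell .
\]
Lemma \ref{Lres} gives $\|\mathcal R_a\|_\e\lesssim1$. The function $(I-\Pi)(v\cdot\nabla Z)$ is microscopic and is $O_Y(\e^{1/8})$. The remaining terms are $O_Y(\e)$, because $E\in H^5(\Omega)$. Hence $\|\Psi(0)\|_\e\le C_0$, with $C_0$ independent of $\e$.

Next,
\[
\CG_Z(r)-\CG_Z(r')=\Gamma(2f_a+2\e Z_2+r+r',r-r')+2\Gamma(Z,r-r')-\e D\bP(r-r'),
\]
and $\|D\bP g\|_Y\lesssim\|g\|_{X_*}$. Let $r=\mathcal TG$ and $r'=\mathcal TG'$, with $\|G\|_\e,\|G'\|_\e\le2C_0$. By \eqref{prod} and Proposition \ref{Plin},
\[
\|\Psi(G)-\Psi(G')\|_\e\lesssim\|r-r'\|_{X_*}+\|Z\|_{X_\infty}\|r-r'\|_X\lesssim(\Lambda^{-1}+\e^{1/16})\|G-G'\|_\e .
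\]
For small $\e$, the map $\Psi$ is thus a contraction of the ball $\{\Pi G=0,\ \|G\|_\e\le2C_0\}$. We take its unique fixed point.

Now let $Z^j\rightharpoonup Z$ in $\mathcal B$, with fixed points $G^j$. Along a subsequence, $G^j\rightharpoonup G$ in $Y$, where $G$ lies in the same ball. Then $r^j=\mathcal TG^j\rightharpoonup r=\mathcal TG$ in $X$. The functions $Z^j$, $Z^j_2$ and $r^j$ are bounded in $C^1_b$, so they converge locally uniformly. The kernel of $\Gamma$ contains the factor $\sqrt{M(v_*)}$, so the collision terms converge by dominated convergence. Hence $\CG_{Z^j}(r^j)\to\CG_Z(r)$ in distributions, and by boundedness weakly in $Y$. It follows that $G$ is the fixed point for $Z$, so the whole sequence converges. Finally, $\CN(f[Z])=\Pi(v\cdot\nabla r-\CG_Z(r))$, which proves the continuity.
\end{proof}

\subsection{The equations of the mean flow}
In this subsection $f=f[Z]$, and $\rho,u,\theta,p,s,\Sigma,J$ are its moments. Write $\mathbf m=(\rho,u,\theta)$, and let $\mathbf m_a$ and $\mathbf m_r=(\rho_r,u_r,\theta_r)$ be the corresponding fields of $a$ and $r$. From \eqref{wq}, \eqref{linest} and \eqref{Zb} we read off
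\begin{gather}
\|f\|_{L^\infty}+\big\||f|_\nu\big\|_{L^6\cap L^\infty}+\|\mathbf m\|_{W^{1,\infty}}\lesssim1,\qquad \big\||f^\perp|_\nu\big\|_{L^3}\lesssim\e\ell,\qquad \|\nabla\bar f^\perp\|\lesssim\e,\label{f1}\\
\|\tilde{\mathbf m}-\mathbf m_a\|_{H^5}+\|\tilde{\mathbf m}\|_{L^4}\lesssim1,\qquad \|\tilde{\mathbf m}\|_{W^{1,3}}\lesssim\ell,\qquad \|\bar{\mathbf m}_r\|_{H^1}\lesssim\Lambda^{-5}=\e^{3/8}.\label{f2}
\end{gather}
For the last bound, note that $\bar{\mathbf m}_r$ has spectrum in $\{|\xi|\ge\Lambda\}$ and is $O_{H^5}(\Lambda^{-1})$.

By \eqref{ans}, the three moments \eqref{b1}--\eqref{b3} are independent of $t$, belong to $L^2$, and have spectrum in $\{|\xi|\le\Lambda\}$. The first equals $\dv\bar u=\dv\bar u_r$, whose spectrum lies in $\{|\xi|\ge\Lambda\}$. It therefore vanishes. Hence $f$ solves \eqref{N} if and only if $\CM=0$ and $\CQ=0$.

\begin{prop}\label{Pmean}
There is a function $\varpi$ with $\nabla\varpi\in L^2$ such that
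\begin{align}
\CM&=\nabla\bar p+O_{L^2}(\e),\label{M0}\\
\e^{-1}\CM&=-\mu\Delta\bar u+\dv(\su\otimes\su)+\nabla\varpi-\sF+O_{\dot H^{-1}}(\e^{3/4}),\label{M1}\\
\e^{-1}\CQ&=-\tfrac52\kappa\Delta\bar\theta+\tfrac52\dv(\vartheta\su)-\sW+O_{\dot H^{-1}}(\e^{3/4}).\label{M2}
\end{align}
\end{prop}

\begin{proof}
Averaging \eqref{b2} and \eqref{b3} in time gives
\begin{equation}\label{avg}
\CM=\nabla\bar p+\dv\bar\Sigma-\e\ol{\rho E},\qquad \CQ=\dv\bar J-\e\ol{u\cdot E}.
\end{equation}
Together with \eqref{f1}, this proves \eqref{M0}.

\emph{Step 1. The mean stress and heat flux.} We pair $\CN(f)^\perp=0$ with $A^\sharp$ and average in time. By \eqref{coef}--\eqref{id2},
\[
\e^{-1}\bar\Sigma=-\mu\sigma(\bar u)+\ol{u\otimes u}-\tfrac13\ol{|u|^2}\,{\rm Id}+\big\langle A^\sharp,\ \ol{\Gamma(f+\bP f,f^\perp)}-v\cdot\nabla\bar f^\perp-\e\ol{Df}\big\rangle .
\]
The last term is $O_{L^2}(\e\ell)$ by \eqref{Gam} and \eqref{f1}, where we move the derivative in $D$ onto $A^\sharp$. In the same way,
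\[
\e^{-1}\bar J=-\tfrac52\kappa\nabla\bar\theta+\tfrac52\ol{\theta u}+O_{L^2}(\e\ell).
\]
We have $\bar u=\su+\bar u_r$ and $\bar\theta=\vartheta+\bar\theta_r$. By \eqref{f2}, $\|(\su,\vartheta)\|_{L^6}\|\bar{\mathbf m}_r\|_{L^3}+\|\bar{\mathbf m}_r\|_{L^4}^2\lesssim\e^{3/4}$. Hence
\[
\ol{u\otimes u}=\su\otimes\su+\ol{\tilde u\otimes\tilde u}+O_{L^2}(\e^{3/4}),\qquad \ol{\theta u}=\vartheta\su+\ol{\tilde\theta\tilde u}+O_{L^2}(\e^{3/4}).
\]
Also $\dv\sigma(\bar u)=\Delta\bar u$. In view of \eqref{avg}, it remains to prove
\begin{align}
\ol{\rho E}-\dv\ol{\tilde u\otimes\tilde u}&=\sF+\nabla\varpi_1+O_{\dot H^{-1}}(\e\ell),\label{goal1}\\
\ol{u\cdot E}-\tfrac52\dv\ol{\tilde\theta\tilde u}&=\sW+O_{\dot H^{-1}}(\e\ell),\label{goal2}
\end{align}
where $\varpi_1$ is the time average of a quadratic form in $\tilde{\mathbf m}$. We then take $\varpi=\e^{-1}\bar p-\frac13\ol{|u|^2}-\varpi_1$. Its gradient lies in $L^2$, since $\mathbf m\in L^\infty$ and $\nabla\mathbf m\in L^2$.

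\emph{Step 2. Vorticity and entropy of the oscillation.} The oscillating parts of \eqref{b1}--\eqref{b3} vanish:
\begin{gather}
\p_t\tilde\rho+\dv\tilde u=0,\label{o1}\\
\p_t\tilde u+\nabla\tilde p+\dv\tilde\Sigma=E+\e\widetilde{\rho E},\qquad \tilde p=c^2(\tilde\rho+\tilde s),\label{o2}\\
\tfrac52\p_t\tilde s+\dv\tilde J=\e\widetilde{u\cdot E}.\label{o3}
\end{gather}
By \eqref{linest}, $\tilde\Sigma-\Sigma_a$ and $\tilde J-J_a$ are $O_{H^5}(\e)$. By \eqref{f1}, $\rho E$ and $u\cdot E$ are $O_{H^1}(1)$. Since $E$ and $\dv\Sigma_a$ are gradients, \eqref{o2} gives $\p_t\curl\tilde u=O_{L^2}(\e)$. By \eqref{o3} and Lemma \ref{Lres}, $\p_t(\tilde s-s_a)=O_{L^2}(\e)$. Poincar\'e's inequality on $\T$ and \eqref{aid} now yield
\begin{equation}\label{osc}
\begin{gathered}
\curl\tilde u=O_{L^2}(\e),\qquad c^2\tilde s=\tfrac23\e\kappa\p_t\rho_a+O_{L^2}(\e),\\
\dv\tilde\Sigma=\tfrac43\e\mu\nabla\p_t\rho_a+O_{L^2}(\e).
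\end{gathered}
\end{equation}

\emph{Step 3. The force.} We have $\dv(\tilde u\otimes\tilde u)=\tilde u\dv\tilde u+\curl\tilde u\times\tilde u+\frac12\nabla|\tilde u|^2$. By \eqref{o1} and an integration by parts in time, $\ol{\tilde u\dv\tilde u}=\ol{\tilde\rho\,\p_t\tilde u}$. We substitute $\p_t\tilde u$ from \eqref{o2} and use $\ol{\rho E}=\ol{\tilde\rho E}$. This gives the exact identity
\begin{equation}\label{ex1}
\ol{\rho E}-\dv\ol{\tilde u\otimes\tilde u}=\ol{\tilde\rho\dv\tilde\Sigma}-c^2\,\ol{\tilde s\nabla\tilde\rho}-\ol{\curl\tilde u\times\tilde u}-\e\ol{\tilde\rho\rho E}+\nabla\varpi_1,
\end{equation}
where $\varpi_1$ is the time average of $\frac12c^2\tilde\rho^2+c^2\tilde\rho\tilde s-\frac12|\tilde u|^2$. We insert \eqref{osc} and replace $\tilde\rho$ by $\rho_a$ in the main terms. By \eqref{wq} and \eqref{f2}, each error is $\e$ times the product of an $O_{L^2}(1)$ factor and an $O_{L^3}(\ell)$ factor. So it is $O_{L^{6/5}}(\e\ell)$. The main terms add up to
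\[
\tfrac43\e\mu\,\ol{\rho_a\nabla\p_t\rho_a}-\tfrac23\e\kappa\,\ol{\p_t\rho_a\nabla\rho_a}=-\e\delta\,\ol{\p_t\rho_a\nabla\rho_a}=\sF .
\]
This proves \eqref{goal1}.

\emph{Step 4. The heat source.} By \eqref{o1}, $\ol{\tilde p\dv\tilde u}=-c^2\,\ol{\tilde s\p_t\tilde\rho}$. We compute $\ol{\tilde u\cdot\nabla\tilde p}$ from \eqref{o2} and use $\frac52\tilde\theta=\tilde p+\frac52\tilde s$. This gives
\begin{equation}\label{ex2}
\ol{u\cdot E}-\tfrac52\dv\ol{\tilde\theta\tilde u}=\ol{\tilde u\cdot\dv\tilde\Sigma}+c^2\,\ol{\tilde s\p_t\tilde\rho}-\e\ol{\rho\tilde u\cdot E}-\tfrac52\dv\ol{\tilde s\tilde u}.
\end{equation}
The last term is $O_{\dot H^{-1}}(\e)$, because $\|\tilde s\tilde u\|\le\|s_a\|_{L^4}\|\tilde u\|_{L^4}+\|\tilde s-s_a\|\|\tilde u\|_{L^\infty}\lesssim\e$. As in Step 3, the other terms equal, up to $O_{L^{6/5}}(\e\ell)$,
\[
\tfrac43\e\mu\,\ol{u_a\cdot\nabla\p_t\rho_a}+\tfrac23\e\kappa\,\ol{(\p_t\rho_a)^2}=\sW+\tfrac43\e\mu\dv\ol{u_a\p_t\rho_a}.
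\]
Since $\|u_a\p_t\rho_a\|\lesssim1$, this proves \eqref{goal2}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We first solve the equations $\CM=0$ and $\CQ=0$.

\begin{prop}\label{Pex}
There is $Z\in\mathcal B$ such that $f=f[Z]$ solves \eqref{N}, and
\begin{gather}
\mu\|\nabla\su\|^2\le\int\sF\cdot\su\dd x+C\e^{5/4},\qquad \tfrac52\kappa\|\nabla\vartheta\|^2\le\int\sW\vartheta\dd x+C\e^{5/4},\label{aEI}\\
\bar f=\Big(\su\cdot v+\vartheta\frac{|v|^2-5}2\Big)\sqrt M+O_{\dot H^1(\R^3;L^2_v)}(\e^{3/4}).\label{fbar}
\end{gather}
\end{prop}

\begin{proof}
Let $Z\in\mathcal B$, and let $Z'\in\CH$ have Schwartz fields $(\pi',\su',\vartheta')$. With the moments $\CM,\CQ$ of $\CN(f[Z])$, define
\[
\mathcal A(Z;Z')=\int\big(\CM\cdot\nabla\pi'+\e^{-1}\CM\cdot\su'+\e^{-1}\CQ\,\vartheta'\big)\dd x .
\]
By Proposition \ref{Paux}, $\mathcal A(\cdot;Z')$ is weakly sequentially continuous on $\mathcal B$. The fields $\bar{\mathbf m}_r$ are orthogonal to functions with spectrum in $\{|\xi|\le\Lambda\}$. So Proposition \ref{Pmean} gives
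\begin{equation}\label{A}
\begin{aligned}
\mathcal A(Z;Z')={}&(Z,Z')_\CH-\int\big(\su\otimes\su:\nabla\su'+\tfrac52\vartheta\su\cdot\nabla\vartheta'\big)\dd x\\
&-\int(\sF\cdot\su'+\sW\vartheta')\dd x+O(\e^{3/4})\|Z'\|_\CH .
\end{aligned}
\end{equation}

Choose increasing finite-dimensional spaces $V_j$ of real Schwartz functions with spectrum in $\{|\xi|\le\Lambda\}$, whose union is dense among the real $L^2$ functions with such spectrum. Choose $V^\sigma_j$ in the same way for divergence-free fields, and let $\CH_j=V_j\times V_j^\sigma\times V_j\subset\CH$. For $Z'=Z\in\CH_j$ the cubic term in \eqref{A} vanishes. If also $\|Z\|_\CH=R\e^{1/2}$, then \eqref{R} gives
\[
\mathcal A(Z;Z)\ge(\e^{1/2}-C\e^{3/4})\|Z\|_\CH>0 .
\]
By Brouwer's theorem there is $Z^j\in\CH_j\cap\mathcal B$ with $\mathcal A(Z^j;Z')=0$ for all $Z'\in\CH_j$. Let $Z\in\mathcal B$ be the weak limit of a subsequence. Then $\mathcal A(Z;Z')=0$ for all $Z'\in\bigcup_j\CH_j$. Now $\CM$ and $\CQ$ lie in $L^2$ and have spectrum in $\{|\xi|\le\Lambda\}$. Hence $\CQ=0$, and both parts of the Helmholtz decomposition of $\CM$ vanish. Thus $\CN(f[Z])=0$. Testing the equation for $Z^j$ with $(0,\su^j,0)$ and $(0,0,\vartheta^j)$, and using lower semicontinuity, we obtain \eqref{aEI}.

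For \eqref{fbar}, note that $\|\nabla\bar p\|+\|\nabla\bar f^\perp\|\lesssim\e$ by \eqref{M0} and \eqref{f1}. We test \eqref{M1} with the divergence-free field $\bar u_r\in H^1$:
\[
\|\nabla\bar u_r\|^2\lesssim\|\su\cdot\nabla\su\|_{L^{3/2}}\|\bar u_r\|_{L^3}+\|\sF\|\|\bar u_r\|+\e^{3/4}\|\nabla\bar u_r\|\lesssim\e^{3/4}\|\bar u_r\|_{H^1}.
\]
As $\bar u_r$ has spectrum in $\{|\xi|\ge1\}$, this gives $\|\nabla\bar u_r\|\lesssim\e^{3/4}$. Testing \eqref{M2} with $\bar\theta_r$ gives the same bound for $\bar\theta_r$.
\end{proof}

Let $f_\e=f$ be this solution. It is of class $C^1$, because $r\in X$ and the other terms in \eqref{ans} are smooth. The bounds \eqref{T1a} follow from \eqref{f1} and \eqref{fbar}. Since $\tilde f-a=f_a^\perp+\tilde r$, the bounds \eqref{T1b} follow from \eqref{wq} and Proposition \ref{Plin}.

It remains to prove $F_\e\ge0$. We estimate the negative part directly, in the spirit of Arkeryd and Nouri \cite{AN}. The function $H=\sqrt M+\e f$ satisfies
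\[
(\p_t+v\cdot\nabla+\e D)H+\e^{-1}\nu_FH=\e^{-1}\Gamma^+(H,H),
\]
where $\nu_F=\iint|(v-v_*)\cdot\omega|F_\e(v_*)\dd\omega\dd v_*$. Since $f$ is bounded, $\nu_F\ge\nu/2$. Let $h=\max\{-H,0\}$. Then $h\le\e|f|$, and $h$ vanishes unless $\sqrt M\lesssim\e$. So $\nu\gtrsim\ell^{1/2}$ wherever $h\neq0$. The positive part of $H$ is at most $\sqrt M+\e|f|$, and therefore
\[
\Gamma^+(H,H)\ge-K_2h-2\e\Gamma^+(|f|,h).
\]
We multiply the equation by $-h$. As $h^2\in C^1$, we get
\[
\tfrac12(\p_t+v\cdot\nabla+\e E\cdot\nabla_v)h^2+\frac{\nu h^2}{2\e}\le\frac\e2E\cdot v\,h^2+\frac1\e hK_2h+2h\,\Gamma^+(|f|,h).
\]
The integral $\mathcal D=\int_\Omega\langle x\rangle^{-4}|h|_\nu^2$ is finite by \eqref{f1}. We integrate the inequality against $\langle x\rangle^{-4}$; the finiteness of $\mathcal D$ justifies the integrations by parts. We use $|\nabla\langle x\rangle^{-4}|\le4\langle x\rangle^{-4}$, the bound \eqref{Gam}, and $\langle K_2h,h\rangle\lesssim|h|_2^2\lesssim\ell^{-1/2}|h|_\nu^2$. The result is
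\[
\mathcal D\le C(\e+\ell^{-1/2})\mathcal D .
\]
Hence $h=0$ for small $\e$, and Theorem \ref{T1} is proved. \qed

\section{Convergence to the streaming equations}

\subsection{Proof of Theorem \ref{T2}}
Let $(U_\e,\Theta_\e)(y)=\e^{-1}(\su,\vartheta)(y/\e)$, with $Z$ from Proposition \ref{Pex}. The rescaling $g\mapsto\e^{-1}g(\cdot/\e)$ multiplies $\dot H^1$-norms by $\e^{-1/2}$. The rescaling $g\mapsto\e^{-3}g(\cdot/\e)$ does the same to $\dot H^{-1}$-norms. Hence $(U_\e,\Theta_\e)$ is bounded in $\dot H^1$, and \eqref{fbar} becomes
\begin{equation}\label{geps}
g_\e=\Big(U_\e\cdot v+\Theta_\e\frac{|v|^2-5}2\Big)\sqrt M+O_{\dot H^1(\R^3;L^2_v)}(\e^{1/4}).
\end{equation}
By \eqref{M1}, \eqref{M2} and \eqref{fbar}, there is a pressure $\mathcal P_\e$ such that
\begin{align*}
\dv(U_\e\otimes U_\e)+\nabla\mathcal P_\e-\mu\Delta U_\e&=\CF_\e+O_{\dot H^{-1}}(\e^{1/4}),\qquad \dv U_\e=0,\\
\tfrac52\dv(\Theta_\e U_\e)-\tfrac52\kappa\Delta\Theta_\e&=\CW_\e+O_{\dot H^{-1}}(\e^{1/4}).
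\end{align*}
Moreover, \eqref{aEI} becomes
\begin{equation}\label{aEI2}
\mu\|\nabla U_\e\|^2\le\int\CF_\e\cdot U_\e\dd y+C\e^{1/4},\qquad \tfrac52\kappa\|\nabla\Theta_\e\|^2\le\int\CW_\e\Theta_\e\dd y+C\e^{1/4}.
\end{equation}
Along a subsequence, $(U_\e,\Theta_\e)\to(U,\Theta)$ weakly in $\dot H^1$ and strongly in $L^q_{\rm loc}$ for $q<6$. By \eqref{geps}, this gives \eqref{conv}. By Lemma \ref{Lforce} we can pass to the limit in the equations, using divergence-free test fields for the first one, and also in \eqref{aEI2}. We obtain \eqref{NSF} and \eqref{EI}, with the pressure
\begin{equation}\label{press}
\mathcal P=\Delta^{-1}\dv\CF-\Delta^{-1}\dv\dv(U\otimes U)\in L^2+L^3 .
\end{equation}
This proves (i).

If every $I_n$ is constant, then $\CF\in L^{6/5}$ is a gradient. Thus $\int\CF\cdot U\dd y=0$, and \eqref{EI} gives $U=0$. Conversely, if $U=0$, then $\curl\CF=0$. This means $\nabla\CW\times y=0$, so $\CW$ is radial. For any $\omega,\omega'\in\mathbb S^2$ we then have
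\[
\sum_{n\ge1}\gamma_n\big(I_n(\omega)-I_n(\omega')\big)e^{-\gamma_n\lambda}=0\qquad\text{for all }\lambda>0 .
\]
The $\gamma_n$ are strictly increasing, so all the coefficients vanish. This proves (ii). \qed

\subsection{Proof of Theorem \ref{T3}}
We use the classical construction and uniqueness argument for steady flows that decay like $|y|^{-1}$; see \cite{Galdi}. Let $\mathcal O$ be the fundamental solution of the Stokes system, so that $|\mathcal O|\lesssim|y|^{-1}$ and $|\nabla\mathcal O|\lesssim|y|^{-2}$. The radial function $\gamma_ne^{-\gamma_n|y|}|y|^{-2}$ has integral $4\pi$. By Newton's theorem, $|\mathcal O*\CF|\le C\mathcal I|y|^{-1}$ with an absolute constant $C$. Also $|y|^{-2}*|y|^{-2}=C|y|^{-1}$. So for small $\mathcal I_0$ the Picard iteration for
\[
V=\mathcal O*\CF-\nabla\mathcal O*(V\otimes V)
\]
converges to a divergence-free field with $|V|\le C\mathcal I/|y|$. By Hardy's inequality,
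\begin{equation}\label{hardy}
\|gV\|\le C\mathcal I\|\nabla g\|\qquad\text{for all }g\in\dot H^1,
\end{equation}
and the same holds for the iterates $V^j$. Thus $\|\nabla V^{j+1}\|\le C\|\CF\|_{L^{6/5}}+C\mathcal I\|\nabla V^j\|$, which shows that $V\in\dot H^1$ and $V\otimes V\in L^2$. The equation for $V$ can therefore be tested with any divergence-free field $b\in\dot H^1$. By density and \eqref{hardy}, $\int(b\cdot\nabla V)\cdot V\dd y=0$ for such $b$.

Let $(U,\Theta)$ be a Leray solution. Testing the equation for $V$ with $V$ and with $U$ gives
\[
\mu\|\nabla V\|^2=\int\CF\cdot V,\qquad \mu\int\nabla V:\nabla U=\int\CF\cdot U+\int(V\cdot\nabla U)\cdot V .
\]
Next we test the equation for $U$ with $\chi(y/\lambda)V$, where $\chi\in C_c^\infty(\{|y|<2\})$ equals one on the unit ball. The pressure term is at most $C\lambda^{-2}\int_{\lambda<|y|<2\lambda}|\mathcal P|$, which tends to zero as $\lambda\to\infty$ by \eqref{press}. The convection term converges by \eqref{hardy}. Hence
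\[
\mu\int\nabla U:\nabla V=\int\CF\cdot V-\int(U\cdot\nabla U)\cdot V .
\]
We combine these three identities with \eqref{EI}. For $b=U-V$ we find
\[
\mu\|\nabla b\|^2\le\int(b\cdot\nabla U)\cdot V=\int(b\cdot\nabla b)\cdot V\le C\mathcal I\|\nabla b\|^2 .
\]
So $U=V$ if $\mathcal I_0$ is small. By \eqref{hardy}, the temperature equation can now be tested with any $g\in\dot H^1$, and $\int gV\cdot\nabla g\dd y=0$. Thus $\Theta$ is unique, and both relations in \eqref{EI} are equalities.

By uniqueness, the whole family $(U_\e,\Theta_\e)$ converges weakly. By \eqref{aEI2}, Lemma \ref{Lforce} and the two equalities,
\[
\limsup_{\e\to0}\|\nabla U_\e\|\le\|\nabla U\|,\qquad \limsup_{\e\to0}\|\nabla\Theta_\e\|\le\|\nabla\Theta\| .
\]
The convergence is therefore strong, and \eqref{geps} completes the proof. \qed

\subsection{Proof of Theorem \ref{T4}}
For \eqref{beam} we have $w_n=\e\psi_n(\e x)e^{in\omega_n\cdot x/c}$ for $1\le n\le m$. Since $\e\langle x\rangle\le\langle\e x\rangle$, the first bound in \eqref{env} holds. Moreover,
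\[
\phi_n=-\e e^{in\omega_n\cdot x/c}\Big[\Big(k_n^2-\frac{n^2}{c^2}\Big)\psi_n+\frac{2in\e}c\,\omega_n\cdot\nabla\psi_n+\e^2\Delta\psi_n\Big](\e x).
\]
As $k_n^2-n^2/c^2=O(\e)$, we get $\|\phi\|_{H^j(\Omega)}\lesssim\e^{1/2}$. So the second bound in \eqref{env} holds too.

Only Lemma \ref{Lforce} has to be replaced. Uniformly in $x$,
\[
\rho_n=\frac{n^2}{c^4}w_n+O(\e^2),\qquad \nabla\rho_n=\frac{in\omega_n}c\rho_n+O(\e^2).
\]
By \eqref{pars}, $(\CF_\e,\CW_\e)$ converges pointwise to the pair stated in the theorem. By \eqref{FWb}, it converges in $L^{6/5}$. The proofs of Theorems \ref{T1} and \ref{T2}\,(i) now apply without change.

Finally, let $\CF\in C_c^\infty(\R^3;\R^3)$, and choose a real $\chi\in C_c^\infty$ equal to one on its support. Take the six directions $\pm\mathbf e_i$ of the coordinate axes. Choose the amplitude $\psi_n$ of the beam with direction $\pm\mathbf e_i$ proportional to $\chi\pm\CF_i$, in such a way that $\CW_n=\frac c4(\chi\pm\CF_i)^2$. Then $c^{-1}\sum_n\CW_n\omega_n=\chi\CF=\CF$. \qed

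\begin{thebibliography}{99}

\bibitem{AN} L. Arkeryd and A. Nouri, The stationary nonlinear Boltzmann equation in a Couette setting with multiple, isolated $L^q$-solutions and hydrodynamic limits, \emph{J. Stat. Phys.} 118 (2005), 849--881.

\bibitem{BGL} C. Bardos, F. Golse and D. Levermore, Fluid dynamic limits of kinetic equations. I. Formal derivations, \emph{J. Stat. Phys.} 63 (1991), 323--344.

\bibitem{BU} C. Bardos and S. Ukai, The classical incompressible Navier--Stokes limit of the Boltzmann equation, \emph{Math. Models Methods Appl. Sci.} 1 (1991), 235--257.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{Deg1} N. Deguchi, Stability analysis of time-periodic solutions to the Navier--Stokes--Fourier system in 3D whole space, arXiv:2601.00034.

\bibitem{Deg2} N. Deguchi, Low Mach number limit for the compressible Navier--Stokes equation with a stationary force, arXiv:2501.08315.

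\bibitem{DN} R. Duan and J. Ni, Three-dimensional time-periodic problem on the Boltzmann equation with external force, arXiv:2604.21339.

\bibitem{DNY} R. Duan, J. Ni and T. Yang, Time-periodic solutions of the Vlasov--Poisson--Boltzmann system with a general external force in $\R^3$, arXiv:2608.05637.

\bibitem{DUYZ} R. Duan, S. Ukai, T. Yang and H. Zhao, Optimal decay estimates on the linearized Boltzmann equation with time dependent force and their applications, \emph{Comm. Math. Phys.} 277 (2008), 189--236.

\bibitem{DFM} O. Dubrovski, J. Friend and O. Manor, Theory of acoustic streaming for arbitrary Reynolds number flow, \emph{J. Fluid Mech.} 975 (2023), A4.

\bibitem{Eckart} C. Eckart, Vortices and streams caused by sound waves, \emph{Phys. Rev.} 73 (1948), 68--76.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit, \emph{Ann. PDE} 4 (2018), no. 1.

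\bibitem{EGM} R. Esposito, Y. Guo and R. Marra, Hydrodynamic limit of a kinetic gas flow past an obstacle, \emph{Comm. Math. Phys.} 364 (2018), 765--823.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{Glassey} R. T. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

\bibitem{GSR} F. Golse and L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, \emph{Invent. Math.} 155 (2004), 81--161.

\bibitem{Guo02} Y. Guo, The Vlasov--Poisson--Boltzmann system near Maxwellians, \emph{Comm. Pure Appl. Math.} 55 (2002), 1104--1135.

\bibitem{Guo06} Y. Guo, Boltzmann diffusive limit beyond the Navier--Stokes approximation, \emph{Comm. Pure Appl. Math.} 59 (2006), 626--687.

\bibitem{KT} Y. Kagei and K. Tsuda, Existence and stability of time periodic solution to the compressible Navier--Stokes equation for time periodic external force with symmetry, \emph{J. Differential Equations} 258 (2015), 399--444.

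\bibitem{LLZZ} Y. Lei, S. Liu, J. Zhang and H. Zhao, Time-periodic solutions of the Boltzmann equation with soft potentials in $\R^3$, arXiv:2607.04618.

\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933), 1--82.

\bibitem{Lighthill} J. Lighthill, Acoustic streaming, \emph{J. Sound Vib.} 61 (1978), 391--418.

\bibitem{LM} P.-L. Lions and N. Masmoudi, Une approche locale de la limite incompressible, \emph{C. R. Acad. Sci. Paris S\'er. I} 329 (1999), 387--392.

\bibitem{Nyborg} W. L. Nyborg, Acoustic streaming due to attenuated plane waves, \emph{J. Acoust. Soc. Am.} 25 (1953), 68--75.

\bibitem{OF} J. Orosco and J. Friend, Modeling fast acoustic streaming: steady-state and transient flow solutions, \emph{Phys. Rev. E} 106 (2022), 045101.

\bibitem{Rayleigh} Lord Rayleigh, On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems, \emph{Philos. Trans. R. Soc. London} 175 (1884), 1--21.

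\bibitem{Riley} N. Riley, Steady streaming, \emph{Annu. Rev. Fluid Mech.} 33 (2001), 43--65.

\bibitem{Tsuda} K. Tsuda, On the existence and stability of time periodic solution to the compressible Navier--Stokes equation on the whole space, \emph{Arch. Ration. Mech. Anal.} 219 (2016), 637--678.

\bibitem{Ukai} S. Ukai, Time-periodic solutions of the Boltzmann equation, \emph{Discrete Contin. Dyn. Syst.} 14 (2006), 579--596.

\end{thebibliography}
\end{document}
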